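\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}^n}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator*{\essup}{ess\,sup}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Barenblatt cracks in nonlinear elasticity]{Energetic evolutions for Barenblatt cracks with free path in nonlinear elasticity}
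\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the existence of quasistatic evolutions for cohesive fracture in a nonlinearly elastic body, in every dimension and with no restriction on the crack path. The deformation is vector valued and the bulk energy is quasiconvex. The cohesive law is any bounded concave law with finite strength. There is no threshold for the activation of a crack or for its irreversibility, and no a priori bound on the deformations. Irreversibility acts on the strength, which a crack never recovers. The limit of the time-discrete cracks carries two damage fields, one read from the residual strength and one from the dissipated energy. The core of the proof is that their difference cannot increase. An example shows that the underlying compactness property fails when the unloading energy is parabolic.
\end{abstract}

\maketitle
\tableofcontents

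\section*{Introduction}

In Barenblatt's theory \cite{Bar} a crack appears when the traction reaches the strength of the material, and its lips go on interacting while they separate. The energy per unit area is a concave function $\psi$ of the opening, with $\psi(0)=0$ and $\psi'(0)<+\infty$. Quasistatic evolutions of this kind have been constructed in several models where the surface that may fail is known in advance. This is the case for cracks with prescribed path \cite{CT,CLO,DMZ}, and for the interface between two sliding plates studied by Bonetti, Cavaterra, Freddi and Riva \cite{BCFR} and by Riva \cite{Riva}, whose paper is our starting point.

A central purpose of the variational approach to fracture \cite{BFM} is, however, to predict where the crack goes. For brittle materials, evolutions with free path were obtained by Francfort and Larsen \cite{FL} for scalar displacements, and by Dal Maso, Francfort and Toader \cite{DFT} in nonlinear elasticity. Much less is known for cohesive materials. Bonacini, Conti and Iurlano \cite{BCI} treat a bar whose cracks become irreversible beyond a threshold opening. The only result we know in higher dimension is the recent theorem of Crismale and Friedrich \cite{CF}. It concerns bounded scalar displacements with quadratic bulk energy, and its proof uses in an essential way an activation threshold $\psi(0^+)>0$, which excludes Barenblatt's laws.

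In this paper we prove a cohesive counterpart of the theorem of \cite{DFT}. We consider deformations $u\colon\Omega\subseteq\R^n\to\R^N$ and, in units where $\psi'(0)=1$, the energy
\begin{equation}\label{intro}
\underbrace{\int f(\nabla u)\d x+|D^cu|}_{\text{bulk energy}}
+\underbrace{\int_{J_u}(1-d)\,|u^+-u^-|\d\HH^{n-1}+\int g(d)\d\HH^{n-1}}_{\text{cohesive energy}} .
\end{equation}
The density $f$ is quasiconvex and may be frame indifferent. It grows linearly, as lower semicontinuity requires when the strength is finite \cite{BBB,CFI}. The damage $d\in[0,1]$ lives on an unknown rectifiable set and cannot decrease in time. The function $g$ is chosen so that minimizing in $d$ returns $\psi$. Thus a crack which has been opened by $\gamma$ keeps the reduced strength $\psi'(\gamma)$. This form of irreversibility is the one proposed by Bourdin, Marigo, Maurini and Zolesi \cite{BMMZ} for the sharp-interface limit of their model; see also \cite{BM}.

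Theorem~\ref{main} states that \eqref{intro} admits energetic solutions for every bounded concave $\psi$ with finite strength. The exponential law of \cite{Riva}, linear softening and Dugdale's law are included. Complete failure is allowed, and no force confines the pieces that break off. For smooth softening laws, $d$ is a function of the true maximal opening. We also prove that the time-discrete scheme converges to such solutions.

The main obstruction was identified in \cite{CF}. The discrete cracks may oscillate, or consist of several sheets which merge in the limit, and then global stability is lost. In \cite{CF} the activation threshold controls these effects. Here a crack is born with zero energy, so we argue differently. We attach two fields to the limit crack. The first, $d$, is such that the cheapest way of separating the material costs at most $1-d$ per unit opening. The second, $b$, is such that $g(b)$ is the dissipated energy. One always has $d\le b$, and oscillation or splitting shows up as $d<b$. We prove a weak stability inequality involving both fields, and deduce from it that $b-d$ cannot increase. Since $b=d$ at the initial time, the two fields agree, and the weak inequality becomes global stability.

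The vector-valued, nonconvex setting raises two further problems. There is no maximum principle, so compactness has to be recovered by moving the detached pieces, without increasing any opening. Moreover, the power of the loads is not determined by the damage. The usual remedy, a different subsequence at each time, does not suffice, since we must compare cracks created at different times along one subsequence. We show that the discrete powers converge strongly, before knowing anything about the limit.

Several tools are borrowed. Testing a weak stability inequality with later configurations, before proving stability, is the strategy of \cite{CF}. Transferring jumps onto level sets is the idea of \cite{FL}. The use of Riemann sums and the convergence of stresses follow \cite{DFT}. Compactness up to piecewise translations goes back to \cite{Fr}; see also \cite{DMT,FS}. A history variable is identified through stability and energy balance in \cite{CLO}.

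Two problems remain open. We do not treat the parabolic unloading energy of \cite{Riva}, for which the set of solutions with free path is in fact not closed. Furthermore, linearized elasticity is covered only after a penalization of large rotations, which may begin arbitrarily far from the origin (Remark~\ref{examples}).

Section~\ref{sec:setting} presents the model and the main result. Section~\ref{sec:approx} introduces approximate evolutions and establishes their compactness properties. The proof is completed in Section~\ref{sec:proof}, and Section~\ref{sec:parabola} contains the example on parabolic unloading.

\section*{Notation and preliminaries}

We fix $n\ge2$ and $N\ge1$. We write $\vee$ and $\wedge$ for maximum and minimum, $\HH:=\HH^{n-1}$, and $\omega$ for the volume of the unit ball of $\R^{n-1}$. A \emph{rectifiable} set is a countably $\HH$-rectifiable Borel set. Relations between functions on such sets are meant $\HH$-a.e.

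On matrices we use the norm $\|\xi\|:=\operatorname{tr}\sqrt{\xi^T\xi}$, which is dual to the operator norm. It satisfies $\|p\otimes\nu\|=|p||\nu|$, and $\|A\xi\|\le\|\xi\|$ if $A$ has operator norm at most $1$. Total variations are computed with this norm.

For $BV$ functions we refer to \cite{AFP}. The \emph{opening} of $v$ is $[v]:=|v^+-v^-|$ on $J_v$, extended by zero. If $\varphi$ is $1$-Lipschitz, then $|D(\varphi\circ v)|\le|Dv|$, and the same follows for the absolutely continuous, Cantor and jump parts. We use the $1$-Lipschitz maps of $\R^N$
\[
\pi_R(p):=\Big(1\wedge\frac R{|p|}\Big)p,\qquad \tau_R(p):=\Big(1\wedge\frac{(2R-|p|)^+}{|p|}\Big)p .
\]
Both are bounded by $R$ and equal the identity for $|p|\le R$, and $\tau_R$ vanishes for $|p|\ge2R$.

Given a bounded open set $U$, we denote by $GBV$ the set of measurable $z\colon U\to\R^N$ such that $\pi_R(z)\in BV(U;\R^N)$ for every $R$. Such a function has an approximate gradient $\nabla z$, and we put
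\[
|D^cz|:=\sup_{R\in\mathbb N}|D^c\pi_R(z)|,\qquad J_z:=\bigcup_{R\in\mathbb N}J_{\pi_R(z)},\qquad [z]:=\sup_{R\in\mathbb N}\,[\pi_R(z)]\in[0,+\infty].
\]
The three sequences are nondecreasing in $R$. We agree that $0\cdot\infty=0$.

For a finite positive measure $\lambda$ on $\overline U$ we set
\[
\Theta(\lambda,x):=\limsup_{\rho\to0}\frac{\lambda(\overline{B_\rho(x)})}{\omega\rho^{n-1}} .
\]
If $\Gamma$ is rectifiable, then for $\HH$-a.e.\ $x\in\Gamma$ this is a finite limit. It is the density of the absolutely continuous part of $\lambda$ with respect to the restriction of $\HH$ to $\Gamma$ \cite[Chapter~2]{AFP}. In particular, it vanishes $\HH$-a.e.\ on $\Gamma$ when $\lambda\ll\LL$.

We need the following case of the semicontinuity theorem of Ambrosio and Dal Maso \cite{ADM} and Fonseca and M\"uller \cite{FM}; see also \cite[Section~5.5]{AFP}.

\begin{thm}\label{thm:lsc}
Let $f\colon\R^{N\times n}\to[0,+\infty)$ be quasiconvex, with $f-\|\cdot\|$ bounded, and let $A$ be a bounded open set. Then $v\mapsto\int_Af(\nabla v)\d x+|D^sv|(A)$ is lower semicontinuous on $BV(A;\R^N)$ with respect to convergence in $L^1$.
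\end{thm}

\section{Setting and main result}\label{sec:setting}

The body occupies a bounded open set $\Omega\subseteq\R^n$ with Lipschitz boundary. To allow cracks on the loaded boundary, we fix a bounded open Lipschitz set $U\supseteq\Omega$ and prescribe the deformation in $U\setminus\Omega$. The Dirichlet boundary is thus $U\cap\partial\Omega$. Bulk integrals are taken over $U$, which only adds a given function of time to the energy.

\subsection{Elastic energy}
The density $f\colon\R^{N\times n}\to[0,+\infty)$ is required to satisfy:
\begin{itemize}
\item[(F1)] $f$ is quasiconvex;
\item[(F2)] $f$ is differentiable, $Df$ is Lipschitz, and $|Df(\xi)\nu|\le1$ for every $\xi$ and every unit vector $\nu$;
\item[(F3)] $f(\xi)\ge\|\xi\|-C$ for some constant $C$.
\end{itemize}
The bound in (F2) says that the traction on any plane is at most the strength. It makes $f$ $1$-Lipschitz for $\|\cdot\|$. Hence $\big|f-\|\cdot\|\big|\le C_0$ for some $C_0$.

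\begin{rmk}\label{examples}
Let $W\ge0$ be a stored energy with $W\ge\|\cdot\|-C$, such that $W-K|\cdot|^2$ is concave for some $K$. To account for infinitesimal cracks, let $f$ be the quasiconvex envelope of
\[
\xi\mapsto\min_P\{W(\xi-P)+\|P\|\}.
\]
The latter function is $1$-Lipschitz and inherits from $W$ the lower bound and the semiconcavity. These three properties pass to $f$ by Dacorogna's formula. A semiconcave function which is convex in each coordinate has Lipschitz gradient, so (F1)--(F3) hold. If $W$ is frame indifferent, so is $f$.

One may take $W=\operatorname{dist}^2(\cdot,SO(n))$, or the squared distance from the linear isometries of $\R^2$ into $\R^3$ for a membrane. Another choice is
\[
W(\xi)=\tfrac12\,\mathbb C\xi_{\rm sym}:\xi_{\rm sym}+\big((|\xi-\xi_{\rm sym}|-M)^+\big)^2,
\]
with $\mathbb C$ a coercive elasticity tensor and $M$ arbitrary. This is linearized elasticity as long as the rotations do not exceed $M$.
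\end{rmk}

\subsection{Cohesive energy}
The loading regime is governed by a function $\psi\colon[0,+\infty)\to[0,+\infty)$ such that
\begin{equation}\label{psi}
\psi\text{ is concave, nondecreasing and bounded},\qquad\psi(0)=0,\qquad\psi'(0)=1.
\end{equation}
For $a\in[0,1]$ let $g(a):=\sup_{y\ge0}\{\psi(y)-(1-a)y\}$. The function $g$ is convex and continuous, and vanishes only at $0$. It is therefore strictly increasing. Since $\psi$ is the minimum of its supporting lines,
\begin{equation}\label{py}
\psi(y)=\min_{a\in[0,1]}p_y(a),\qquad\text{where }p_y(a):=(1-a)y+g(a).
\end{equation}
Dugdale's law corresponds to a linear $g$, linear softening to a quadratic $g$, and $\psi(y)=1-e^{-y}$ to $g(a)=a+(1-a)\log(1-a)$.

We denote by $\ZZ$ the set of Borel functions $d\colon U\to[0,1]$ which vanish outside a rectifiable subset of $U\cap\overline\Omega$ and have finite dissipated energy
\[
\DD(d):=\int_Ug(d)\d\HH .
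\]

Let $a_y$ be a minimizer in \eqref{py}. The energy that a crack with opening $y$ and damage $a$ can save by further damage is
\begin{equation}\label{Q}
Q(y,a):=p_y(a)-\min_{[a,1]}p_y=p_y(a)-p_y(a\vee a_y)=p_y(a\wedge a_y)-p_y(a_y).
\end{equation}
Since $p_y$ is convex, $Q(y,\cdot)$ is continuous, convex and nonincreasing. Moreover $0\le Q(y,a)\le(1-a)y$.

If $\psi$ is of class $C^1$, the only minimizer in \eqref{py} is $a_y=1-\psi'(y)$. A crack whose largest past opening is $\gamma$ then has the loading-unloading density
\begin{equation}\label{Phi}
\Phi(y,\gamma):=\min_{[a_\gamma,1]}p_y=
\begin{cases}\psi(\gamma)+\psi'(\gamma)(y-\gamma),&\text{if }y<\gamma,\\ \psi(y),&\text{otherwise.}\end{cases}
\end{equation}
We also set $\psi'(+\infty):=0$ and $a_{+\infty}:=1$.

\subsection{External loading and initial conditions}
The evolution is driven by a boundary datum
\begin{equation}\label{load}
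w\in AC([0,T];H^1(U;\R^N)).
\end{equation}
We write the deformation as $u=w(t)+z$, with
\[
z\in\VV:=\{z\in GBV:\ z=0\text{ a.e.\ in }U\setminus\Omega\}.
\]
For a Borel set $A\subseteq U$ we define
\begin{align*}
\BB(t,z;A)&:=\int_Af(\nabla z+\nabla w(t))\d x+|D^cz|(A),\\
\EE(t,z,d;A)&:=\BB(t,z;A)+\int_{A\cap J_z}(1-d)[z]\d\HH,
\end{align*}
and we omit $A$ when $A=U$. The total energy and the power of the loading are
\[
\FF(t,z,d):=\EE(t,z,d)+\DD(d),\qquad \PP(t,z):=\int_UDf(\nabla z+\nabla w(t)):\nabla\dot w(t)\d x .
\]
The initial state $(z^0,d^0)\in\VV\times\ZZ$ is assumed to be stable:
\begin{equation}\label{init}
\FF(0,z^0,d^0)\le\FF(0,v,a)\qquad\text{for all }(v,a)\in\VV\times\ZZ\text{ with }a\ge d^0 .
\end{equation}
If $\nabla w(0)$ minimizes $f$ a.e., as for an undeformed body, this holds with $z^0=0$ and any $d^0\in\ZZ$.

We record some estimates. The function $\Lambda:=C_0+\|\nabla w(0)\|+\int_0^T\|\nabla\dot w(s)\|\d s$ belongs to $L^1(U)$, and for every $t$
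\begin{equation}\label{Lambda}
\big|f(\xi+\nabla w(t))-\|\xi\|\big|\le\Lambda\qquad\text{a.e.\ in $U$, for all }\xi .
\end{equation}
Let $\varphi$ be either $\pi_R$ or a compactly supported $1$-Lipschitz map of $\R^N$, and suppose that $\varphi$ is locally a translation in an open set $O$. Then \eqref{Lambda} gives
\begin{equation}\label{compose}
\EE(t,\varphi(z),d;A)\le\EE(t,z,d;A)+2\int_{A\cap\{z\notin O\}}\Lambda\d x .
\end{equation}
In particular,
\begin{equation}\label{trunc}
\limsup_{R\to\infty}\EE(t,\pi_R(z),d)\le\EE(t,z,d).
\end{equation}
Finally, for a state of finite energy and $\sigma:=Df(\nabla z+\nabla w(t))$, assumption (F2) yields
\begin{equation}\label{taylor}
\Big|\FF(t,z,d)-\FF(s,z,d)-\int_U\sigma:\nabla(w(t)-w(s))\d x\Big|\le C\|w(t)-w(s)\|_{H^1}^2 .
\end{equation}

\subsection{Energetic solutions}
We adopt the usual notion of solution for rate-independent systems \cite{MR}.

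\begin{defi}\label{def:sol}
A map $(z,d)\colon[0,T]\to\VV\times\ZZ$ with $(z(0),d(0))=(z^0,d^0)$ is an \emph{energetic solution} if $t\mapsto\PP(t,z(t))$ is integrable and, for every $t\in[0,T]$,
\begin{itemize}
\item[(IR)] $d(s)\le d(t)$ for all $s\le t$;
\item[(GS)] $\FF(t,z(t),d(t))\le\FF(t,v,a)$ for all $(v,a)\in\VV\times\ZZ$ with $a\ge d(t)$;
\item[(EB)] $\displaystyle\FF(t,z(t),d(t))=\FF(0,z^0,d^0)+\int_0^t\PP(s,z(s))\d s$.
\end{itemize}
\end{defi}

\begin{thm}\label{main}
Assume \textup{(F1)--(F3)}, \eqref{psi}, \eqref{load} and \eqref{init}. Then there exists an energetic solution.

If moreover $\psi$ is of class $C^1$ and $\psi'<1$ in $(0,+\infty)$, then every energetic solution satisfies, for all $t\in[0,T]$,
\begin{equation}\label{history}
d(t)=d^0\vee\big(1-\psi'(\delta_h(t))\big),\qquad\text{where }\delta_h(t):=\essup_{s\in[0,t]}\,[z(s)] .
\end{equation}
\end{thm}

The supremum in \eqref{history} is the lattice supremum with respect to $\HH$. When $d^0=0$, formula \eqref{history} turns (GS) and (EB) into stability and energy balance for $\BB(t,v)+\int\Phi([v],\delta_h(t))\d\HH$, with $\Phi$ as in \eqref{Phi}. As in the main theorem of \cite{Riva}, the only memory variable is then the maximal opening actually reached.

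\section{Approximate evolutions}\label{sec:approx}

The assumptions of the first part of Theorem~\ref{main} are in force in this section and in the next one.

\subsection{Time-discretization scheme}

\begin{defi}\label{def:approx}
The maps $(z_m,d_m)\colon[0,T]\to\VV\times\ZZ$ form a \emph{sequence of approximate evolutions} if they start from $(z^0,d^0)$, satisfy \textup{(IR)}, and have the following properties. Set $F_m(t):=\FF(t,z_m(t),d_m(t))$ and $\theta_m(t):=\PP(t,z_m(t))$. Then $\theta_m$ is measurable, and there are numbers $\eps_m\to0$ such that, for $0\le s\le t\le T$,
\begin{gather}
F_m(t)\le\FF(t,v,a)+\eps_m\qquad\text{for all }(v,a)\in\VV\times\ZZ\text{ with }a\ge d_m(t),\label{A1}\\
F_m(t)\le F_m(s)+\int_s^t\theta_m(r)\d r+\eps_m.\label{A2}
\end{gather}
\end{defi}

Minimizing Movements provide such a sequence. Let $t^j:=jT/m$. Given $d^{j-1}$, choose $(z^j,d^j)\in\VV\times\ZZ$ with $d^j\ge d^{j-1}$ and
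\[
\FF(t^j,z^j,d^j)\le\inf\{\FF(t^j,v,a):\ (v,a)\in\VV\times\ZZ,\ a\ge d^{j-1}\}+m^{-2}.
\]
Set $(z_m(t),d_m(t)):=(z^j,d^j)$ for $t^j\le t<t^{j+1}$. Between two nodes, $F_m$ is absolutely continuous with derivative $\theta_m$. At a node it jumps upwards by at most $m^{-2}$, since the previous state is a competitor. Both \eqref{A1} and \eqref{A2} therefore hold with
\[
\eps_m=\frac1m+2\max_j\int_{t^{j-1}}^{t^j}\!\int_U\|\nabla\dot w\|\d x\d s,
\]
where \eqref{init} is used in the first interval. The existence part of Theorem~\ref{main} is thus contained in the next statement.

\begin{thm}\label{compact}
For every sequence of approximate evolutions there are a subsequence and an energetic solution $(z,d)$ such that, for all $t\in[0,T]$,
\[
\EE(t,z_m(t),d_m(t))\to\EE(t,z(t),d(t)),\qquad g(d_m(t))\HH\overset{*}{\rightharpoonup}g(d(t))\HH\quad\text{on }\overline U .
\]
Along a further subsequence depending on $t$, the modifications of $z_m(t)$ given by Lemma~\ref{lem:compact} converge in measure to $z(t)$.
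\end{thm}

\subsection{Convergence of the power}

\begin{prop}\label{prop:power}
Up to a subsequence, the following hold.
\begin{itemize}
\item[(i)] $F_m$ converges pointwise to an absolutely continuous function $F$.
\item[(ii)] There is a set $G\subseteq(0,T)$ of full measure in which $F$ and $w$ are differentiable and $\theta_m\to F'$.
\item[(iii)] For every $t$, the measures $g(d_m(t))\HH$ converge weakly$^*$ on $\overline U$ to a measure $\lambda_t$, which is nondecreasing in $t$.
\end{itemize}
\end{prop}
\begin{proof}
By (F2), every power is bounded by the integrable function $\beta(t):=\int_U\|\nabla\dot w(t)\|\d x$. For $s<t$, we test \eqref{A1} at time $s$ with the state at time $t$:
\begin{equation}\label{backward}
F_m(s)\le\FF(s,z_m(t),d_m(t))+\eps_m .
\end{equation}
With \eqref{A2}, this gives $|F_m(t)-F_m(s)|\le\int_s^t\beta+\eps_m$, and (i) follows. In particular the energies are bounded. We obtain (iii) from Helly's theorem, testing the measures with a countable dense family of nonnegative continuous functions.

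Let $F$ and $w$ be differentiable at $t$. From \eqref{backward} and \eqref{taylor},
\[
(t-s)\theta_m(t)\le F_m(t)-F_m(s)+\eps_m+o(t-s),
\]
where the last term does not depend on $m$. Letting $m\to\infty$ and then $s\uparrow t$, we find $\limsup_m\theta_m(t)\le F'(t)$. Hence $(\theta_m-F')^+\to0$ in $L^1(0,T)$, by dominated convergence. On the other hand, \eqref{A2} gives $\liminf_m\int_0^T(\theta_m-F')\d t\ge0$. So $\theta_m\to F'$ in $L^1(0,T)$, and a further subsequence converges a.e.
\end{proof}

The work will be approximated by Riemann sums, in the following variant of \cite[Lemma~4.12]{DFT}.

\begin{lemma}\label{riemann}
Let $\theta\in L^1(0,T)$ and $\dot w$ be defined in a set $G$ of full measure, and let $r\in(0,T]$. There is a sequence of partitions $0=t_0<\dots<t_J=r$, with vanishing mesh and interior nodes in $G$, which has the following property. Whenever states $(z_i,d_i)$ of finite energy satisfy $\PP(t_i,z_i)=\theta(t_i)$ for $0<i<J$, one has
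\[
\sum_{i=1}^J\big(\FF(t_i,z_i,d_i)-\FF(t_{i-1},z_i,d_i)\big)\longrightarrow\int_0^r\theta\d s .
\]
\end{lemma}
\begin{proof}
Extend $P:=(\theta,\dot w)$, which takes values in $X:=\R\times H^1$, by zero outside $(0,r)$. The mean over $c\in(0,h)$ of
\[
\sum_{i\in\mathbb Z}\int_{c+(i-1)h}^{c+ih}\|P(c+ih)-P(s)\|_X\d s
\]
equals $\frac1h\int_0^h\|P-P(\cdot-s)\|_{L^1(\R;X)}\d s$, which vanishes as $h\to0$. Choose $c$ such that the sum is at most its mean and the points $c+ih\in(0,r)$ lie in $G$. These are the interior nodes.

The claim now follows from \eqref{taylor}. Indeed, $Df$ is bounded, the last interval gives a vanishing contribution, and $\sum_i\|w(t_i)-w(t_{i-1})\|_{H^1}^2\to0$.
\end{proof}

\subsection{Compactness and lower semicontinuity}

Detached pieces may drift to infinity. We bring them back by composing with a $1$-Lipschitz map, so that no opening increases.

\begin{lemma}\label{lem:compact}
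Let $(z_m,d_m)\in\VV\times\ZZ$ satisfy $\sup_m\FF(t,z_m,d_m)<+\infty$. Along a subsequence there are $\hat z_m,z\in\VV$ such that $\hat z_m\to z$ in measure and
\[
\LL(\{\nabla\hat z_m\ne\nabla z_m\})\to0,\qquad\EE(t,\hat z_m,d_m)\le\EE(t,z_m,d_m)+o(1).
\]
\end{lemma}
\begin{proof}
Since $y\wedge1\le2(1-a)y+g(a)/g(1/2)$, we have
\begin{equation}\label{GBVbound}
\int_U\|\nabla z_m\|\d x+|D^cz_m|(U)+\int_{J_{z_m}}[z_m]\wedge1\d\HH\le C .
\end{equation}
Let $\eta\in C^1_c(\R^N)$ be equal to $1$ on $[0,1]^N$, and put $\eta_q:=\eta(\cdot-q)$ for $q\in\mathbb Z^N$. The supports have bounded overlap, so the chain rule and \eqref{GBVbound} give $\sum_q\|\eta_q(z_m)\|_{BV(U)}\le C$. By the Sobolev inequality,
\[
\sum_{q\in\mathbb Z^N}\LL\big(\{z_m\in q+[0,1)^N\}\big)^{1-1/n}\le C .
\]
List the cubes $q_m^j+[0,1)^N$, $j\ge1$, by decreasing measure of their preimage, in such a way that all those with a preimage of positive measure appear. The $j$-th preimage has measure at most $Cj^{-n/(n-1)}$. Hence the preimages of the first $J$ cubes cover $U$ up to a set whose measure vanishes as $J\to\infty$, uniformly in $m$.

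Set $q_m^0:=0$. Along a subsequence, each difference $q_m^i-q_m^j$ either is bounded or tends to infinity. Boundedness is an equivalence relation on the indices. Let $S$ contain one index from each class, with $0\in S$. Choose $L_m\to\infty$ so slowly that $|q_m^i-q_m^j|>4L_m$ for all distinct $i,j\in S$ not exceeding $L_m$, and put
\[
\varphi_m:=\sum_{j\in S,\ j\le L_m}\tau_{L_m}(\cdot-q_m^j),\qquad\hat z_m:=\varphi_m(z_m).
\]
The summands have disjoint supports. So $\varphi_m$ is $1$-Lipschitz and $\varphi_m(0)=0$, and $\hat z_m\in\VV$.

Fix $J$. For large $m$, near each of the first $J$ cubes $\varphi_m$ is a translation, and it is bounded there by a constant depending only on $J$. This proves the assertion on the gradients and, by \eqref{compose}, the one on the energies. It also shows that
\[
\lim_{R\to\infty}\limsup_m\LL(\{|\hat z_m|>R\})=0 .
\]
By \eqref{GBVbound}, $\pi_R(\hat z_m)$ is bounded in $BV$ for each $R$. A diagonal subsequence of $\hat z_m$ thus converges in measure to some $z\in\VV$.
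\end{proof}

\begin{lemma}\label{lem:lsc}
Let $(z_m,d_m)\in\VV\times\ZZ$ have bounded total energy at time $t$. Suppose that $z_m\to z\in\VV$ in measure and $\EE(t,z_m,d_m;\cdot)\overset{*}{\rightharpoonup}\mu$ on $\overline U$. Then $\mu\ge\BB(t,z;\cdot)$. The same holds with any function of $H^1(U;\R^N)$ in place of $w(t)$.
\end{lemma}
\begin{proof}
By \eqref{compose}, it suffices to prove the statement for the sequences $\pi_R(z_m)$ and then let $R\to\infty$. We may therefore assume that $z_m$ is bounded in $L^\infty$, hence in $BV$. We may also assume that $z_m\to z$ a.e.\ and $g(d_m)\HH\overset{*}{\rightharpoonup}\lambda$.

Fix $c,\eps\in(0,1)$ and $q\in\mathbb Q^N$. Put $v_m:=\tau_\eps(z_m-q)$ and $v:=\tau_\eps(z-q)$. Distinguishing the cases $d_m\le c$ and $d_m>c$, we get
\[
(1-c)[v_m]\le(1-d_m)[v_m]+\frac{2\eps}{g(c)}\,g(d_m).
\]
We combine this with \eqref{compose} and apply Theorem~\ref{thm:lsc} to $v_m+w(t)$. The result is that
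\begin{equation}\label{localized}
(1-c)\,\BB(t,v;\cdot)\le\mu+\frac{2\eps}{g(c)}\,\lambda+2\Lambda\chi_{\{|z-q|\ge\eps\}}\LL ,
\end{equation}
when the left-hand side is evaluated on an open set $A\subset\subset U$ and the right-hand side on $\overline A$. By regularity, \eqref{localized} holds on every Borel subset of $U$.

Let $A_q$ be the set where $z$ has an approximate limit belonging to $B_\eps(q)$. On $A_q$ the last measure in \eqref{localized} vanishes. Moreover $\BB(t,v;\cdot)=\BB(t,z;\cdot)$ there, by locality of the diffuse part of the derivative \cite[Proposition~3.92]{AFP}. The sets $A_q$ cover $U$ up to a set which is negligible for $\LL+|D^cz|$. Hence
\[
(1-c)\,\BB(t,z;\cdot)\le\mu+\frac{2\eps}{g(c)}\,\lambda .
\]
We let $\eps\to0$ and then $c\to0$. Replacing $w(t)$ only changes $\Lambda$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

We prove Theorem~\ref{compact} in Sections~\ref{sub:extract}--\ref{sub:equal}, and formula \eqref{history} in Section~\ref{sub:history}.

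\subsection{Extraction of convergent subsequences}\label{sub:extract}
We start from the subsequence of Proposition~\ref{prop:power}. For each $r\in(0,T]$ we fix the partitions of $[0,r]$ given by Lemma~\ref{riemann} for $\theta=F'$ and for the set $G$ of that proposition.

Fix $t\in[0,T]$. Let $I$ be the smallest set which contains $0$ and $t$ and, together with any $r>0$, all the nodes of the partitions of $[0,r]$. This set is countable. By Lemma~\ref{lem:compact} and a diagonal argument, along a further subsequence we have, for all $r\in I$,
\[
\hat z_m(r)\to z(r)\ \text{in measure},\qquad\mu_m(r):=\EE(r,\hat z_m(r),d_m(r);\cdot)\overset{*}{\rightharpoonup}\mu_r\ \text{on }\overline U .
\]
For $r=0$ we take $\hat z_m(0)=z^0$. By \eqref{A1}, the modification cannot lower the energy by more than $\eps_m$. Therefore
\begin{equation}\label{masses}
\mu_r(\overline U)=\lim_m\EE(r,z_m(r),d_m(r)),\qquad F(r)=\mu_r(\overline U)+\lambda_r(\overline U).
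\end{equation}

We now define the two damage fields. The first records the strength that the cracks have exhibited so far. We put
\[
d(r):=d^0\vee\sup_{s\in I,\ s\le r}\hat d(s),\qquad\text{where}\quad\hat d(s):=\Big(1-\frac{\Theta(\mu_s,\cdot)}{[z(s)]}\Big)^+\quad\text{on }J_{z(s)},
\]
and $\hat d(s):=0$ elsewhere. The second records the dissipated energy:
\[
\ell(r):=\Theta(\lambda_r,\cdot),\qquad b(r):=g^{-1}\big(\ell(r)\wedge g(1)\big).
\]
Both fields are nondecreasing in $r$, and $d(r)$ vanishes outside a rectifiable subset of $U\cap\overline\Omega$. On every rectifiable set, $b(0)=d^0$.

On $J_{z(r)}$ we have $\Theta(\mu_r,\cdot)\ge(1-d(r))[z(r)]$. Since $\BB(r,z(r);\cdot)$ does not charge this set, Lemma~\ref{lem:lsc} gives
\begin{equation}\label{lower}
\mu_r\ge\EE(r,z(r),d(r);\cdot).
\end{equation}

\subsection{Transfer of jumps}\label{sub:transfer}
On rectifiable subsets of $U\cap\overline\Omega$ we orient the normal $\nu$ so that it points into $\Omega$ at the points of $\partial\Omega$. Thus $v^-=0$ on $J_v\cap\partial\Omega$ for every $v\in\VV\cap BV$. For numbers $q_m^\rho$ we write
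\[
\mathsf L[q_m^\rho]:=\limsup_{\rho\to0}\ \limsup_{m\to\infty}\ \frac{q_m^\rho}{\omega\rho^{n-1}} .
\]
Given $x$ and $\nu$, let $B_\rho^+:=\{x'\in B_\rho(x):(x'-x)\cdot\nu>0\}$.

\begin{defi}
A \emph{cut} at $(x,\nu)$ is a family of sets of finite perimeter $E_m^\rho\subseteq B_\rho(x)\cap\Omega$, defined for small $\rho$, such that
\[
\mathsf L\big[\rho^{-1}\LL(E_m^\rho\triangle B_\rho^+)\big]=0 .
\]
We write $\Sigma_m^\rho:=B_\rho(x)\cap\partial^*E_m^\rho$.
\end{defi}

If $x\in\Omega$, passing to complements turns a cut at $(x,\nu)$ into a cut at $(x,-\nu)$. No upper bound on the area of $\Sigma_m^\rho$ is required.

\begin{lemma}\label{cuts}
Let $r\in I$ and let $\Gamma\subseteq U\cap\overline\Omega$ be rectifiable. For $\HH$-a.e.\ $x\in\Gamma$ there is a cut at $(x,\nu(x))$ such that
\begin{equation}\label{cheap}
\mathsf L\Big[\int_{\Sigma_m^\rho}(1-d_m(r))\d\HH\Big]\le1-d(r,x).
\end{equation}
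\end{lemma}
\begin{proof}
Almost every $x\in\Gamma\cap\Omega$ lies on a $C^1$ hypersurface with normal $\nu(x)$, and is a Lebesgue point of $d^0$ on it. One side of this hypersurface defines a cut. Since $d_m(r)\ge d^0$, the left-hand side of \eqref{cheap} is at most $1-d^0(x)$ for this cut. At almost every $x\in\Gamma\cap\partial\Omega$ the sets $B_\rho(x)\cap\Omega$ give the same bound.

Now let $s\in I$ with $s\le r$, and let $R\in\mathbb N$. The functions $v_m:=\pi_R(\hat z_m(s))$ converge to $v:=\pi_R(z(s))$ in $L^1$. At almost every $x\in\Gamma\cap J_v$ the two normals can be taken equal, $\Theta(\mu_s,x)$ is finite, and $\Theta(\Lambda\LL,x)=0$. Fix such a point and put $y:=[v](x)$. We project onto the direction of the jump:
\[
\phi_m:=(v_m-v^-(x))\cdot\frac{v^+(x)-v^-(x)}{y},\qquad E(c):=\{\phi_m>c\}\cap B_\rho(x),\quad0<c<y .
\]
For small $\rho$ these sets lie in $\Omega$, up to null sets. For $x\in\partial\Omega$ this is because $v^-(x)=0$.

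By the coarea formula, the inequality $|D\phi_m|\le|Dv_m|$ and \eqref{Lambda},
\[
\int_0^y\!\int_{B_\rho(x)\cap\partial^*E(c)}(1-d_m(s))\d\HH\d c\le\mu_m(s)(B_\rho(x))+\int_{B_\rho(x)}\Lambda\d x' .
\]
Furthermore,
\[
\int_0^y\LL(E(c)\triangle B_\rho^+)\d c\le\int_{B_\rho(x)}|\phi_m-y\chi_{B_\rho^+}|\d x' .
\]
Since $x\in J_v$, the limit in $m$ of the last integral is at most $\kappa_\rho^2\rho^n$, for suitable $\kappa_\rho>0$ vanishing with $\rho$. Choose $c=c(m,\rho)$ such that $E(c)$ has finite perimeter and
\[
\int_{B_\rho(x)\cap\partial^*E(c)}(1-d_m(s))\d\HH+\frac{\LL(E(c)\triangle B_\rho^+)}{\kappa_\rho\rho}
\]
does not exceed its mean over $(0,y)$. The value of $\mathsf L$ on this quantity is at most $\Theta(\mu_s,x)/y$. So the chosen sets form a cut. As $d_m(r)\ge d_m(s)$, the left-hand side of \eqref{cheap} is at most $\Theta(\mu_s,x)/y$.

The infimum of the countably many bounds obtained so far is $1-d(r,x)$. We conclude by a diagonal argument in $\rho$.
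\end{proof}

\begin{lemma}\label{jensen}
Let $r\in I$, and let $\varrho\colon[0,1]\to[0,+\infty)$ be continuous, convex and nonincreasing. Every cut at $(x,\nu)$ satisfies
\[
\liminf_{\rho\to0}\ \liminf_{m\to\infty}\ \frac1{\omega\rho^{n-1}}\int_{\Sigma_m^\rho}\varrho(d_m(r))\d\HH\ge\varrho(b(r,x)).
\]
In particular $d(r)\le b(r)$, so that $\lambda_r\ge g(d(r))\HH$ and $d(r)\in\ZZ$.
\end{lemma}
\begin{proof}
After rescaling to the unit ball, lower semicontinuity of the perimeter gives
\[
\liminf_\rho\liminf_m\frac{\HH(\Sigma_m^\rho)}{\omega\rho^{n-1}}\ge1 .
\]
Let $\bar d_m^\rho$ be the mean of $d_m(r)$ on $\Sigma_m^\rho$. By Jensen's inequality,
\[
\HH(\Sigma_m^\rho)\,g(\bar d_m^\rho)\le\int_{B_\rho(x)}g(d_m(r))\d\HH,\qquad\int_{\Sigma_m^\rho}\varrho(d_m(r))\d\HH\ge\HH(\Sigma_m^\rho)\,\varrho(\bar d_m^\rho).
\]
The first inequality gives $\limsup_\rho\limsup_m\bar d_m^\rho\le b(r,x)$, and the second then gives the claim. For the last assertion, take $\varrho(a)=1-a$ and use \eqref{cheap}.
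\end{proof}

In particular $d(0)=b(0)=d^0$ on every rectifiable set.

Let $s\in I$ and $y>0$. We call $h\in\R$ a \emph{price} of the opening $y$, at $(x,\nu)$ and at time $s$, if there are a cut at $(x,\nu)$ and fields $a_m^\rho\in\ZZ$ with the following properties. One has $a_m^\rho\ge d_m(s)$, with equality outside $B_\rho(x)$, and
\begin{equation}\label{price}
\mathsf L[c_m^\rho]\le h,\qquad\text{where }c_m^\rho:=y\int_{\Sigma_m^\rho}(1-a_m^\rho)\d\HH+\DD(a_m^\rho)-\DD(d_m(s)).
\end{equation}
Prices do not involve the direction of the jump. A cut produced by one jump can carry any other.

\begin{lemma}\label{transfer}
Let $s\in I$ and $v\in\VV\cap BV$. Let $h$ be a Borel function on $J_v$ with $0\le h\le[v]$. Suppose that, for $\HH$-a.e.\ $x\in J_v$, the number $h(x)$ is a price of $[v](x)$ at $(x,\nu(x))$ and at time $s$. Then
\[
\mu_s(\overline U)\le\BB(s,v)+\int_{J_v}h\d\HH .
\]
\end{lemma}
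\begin{proof}
Fix $\eta\in(0,1)$ and an open set $O$ with $J_v\subseteq O\subseteq U$ and $\int_O\Lambda<\eta$. Let $\vartheta:=|D^jv|$. Given $x\in J_v$ and the cut from \eqref{price}, we put
\[
\zeta_m^\rho:=v^-(x)+(v^+(x)-v^-(x))\chi_{E_m^\rho}\qquad\text{in }B:=B_\rho(x).
\]
At $\vartheta$-a.e.\ $x$, the measures $\vartheta$ and $|Dv|$ have $(n-1)$-dimensional density $[v](x)>0$, and the measure $h\HH$ on $J_v$ has density $h(x)$. For all small $\rho$ we therefore have $\overline B\subseteq O$ and
\begin{gather}
\limsup_mc_m^\rho\le\int_{J_v\cap B}h\d\HH+\eta\,\vartheta(B),\label{t1}\\
\limsup_m\frac1{\eta\rho}\int_B|\zeta_m^\rho-v|\d x'\le\eta\,\vartheta(B),\qquad|Dv|\big(B\setminus B_{(1-\eta)\rho}(x)\big)\le n\eta\,\vartheta(B).\label{t2}
\end{gather}
We also require that $\vartheta(\partial B)=0$, and that $B\subseteq\Omega$ if $x\in\Omega$. By the Vitali--Besicovitch theorem, finitely many such balls with disjoint closures cover $U$ up to a set of $\vartheta$-measure less than $\eta$.

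In each of these balls let $\chi$ be the radial cut-off which equals $1$ in $B_{(1-\eta)\rho}(x)$, vanishes on $\partial B$ and has slope $1/(\eta\rho)$ in between. We define there
\[
v_m:=(1-\chi)v+\chi\zeta_m^\rho,\qquad a_m:=a_m^\rho .
\]
Outside the balls we put $v_m:=v$ and $a_m:=d_m(s)$. If $x\in\partial\Omega$, then $\zeta_m^\rho=0$ in $B\setminus\Omega$. Hence $v_m\in\VV$.

By \eqref{Lambda} and the product rule, in each ball
\begin{align*}
\EE(s,v_m,a_m;B)\le{}&\int_B\Lambda\d x'+[v](x)\int_{\Sigma_m^\rho}(1-a_m^\rho)\d\HH\\
&+|Dv|\big(B\setminus B_{(1-\eta)\rho}(x)\big)+\frac1{\eta\rho}\int_B|\zeta_m^\rho-v|\d x' .
\end{align*}
Outside the balls the energy is at most $\BB(s,v)+\eta$. Summing, and using \eqref{t1} and \eqref{t2}, we obtain
\[
\limsup_m\big(\FF(s,v_m,a_m)-\DD(d_m(s))\big)\le\BB(s,v)+\int_{J_v}h\d\HH+\eta\big(2+(n+2)\vartheta(U)\big).
\]
By \eqref{A1} and \eqref{masses}, the left-hand side is at least $\mu_s(\overline U)$. We let $\eta\to0$.
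\end{proof}

We come to the weak form of stability. It offers a competitor two options at each point: to buy the damage of a later time, or to damage the present cut further.

\begin{prop}\label{weak}
Let $s\le r$ belong to $I$, and let $v\in\VV\cap BV$. Then
\begin{equation}\label{weakstab}
\mu_s(\overline U)\le\BB(s,v)+\int_{J_v}h_1\wedge h_2\d\HH,
\end{equation}
where
\[
h_1:=(1-d(r))[v]+\ell(r)-\ell(s),\qquad h_2:=(1-d(s))[v]-Q([v],b(s)).
\]
\end{prop}
\begin{proof}
We have $h_1\ge0$. Since $d(s)\le b(s)$, we also have $0\le h_2\le[v]$. By Lemma~\ref{transfer}, it is enough to show that both $h_1(x)$ and $h_2(x)$ are prices of $y:=[v](x)$, for a.e.\ $x\in J_v$.

For $h_1$, take the cut of Lemma~\ref{cuts} at time $r$, and let $a_m^\rho:=d_m(r)$ in $B_\rho(x)$. It suffices to add \eqref{cheap}, multiplied by $y$, to
\[
\mathsf L\big[\DD(a_m^\rho)-\DD(d_m(s))\big]\le\Theta(\lambda_r-\lambda_s,x)=\ell(r,x)-\ell(s,x).
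\]

For $h_2$, take the cut of Lemma~\ref{cuts} at time $s$. Let $a_m^\rho:=d_m(s)\vee a_y$ on $\Sigma_m^\rho$, and $a_m^\rho:=d_m(s)$ elsewhere. By \eqref{Q},
\[
c_m^\rho=y\int_{\Sigma_m^\rho}(1-d_m(s))\d\HH-\int_{\Sigma_m^\rho}Q(y,d_m(s))\d\HH .
\]
We estimate the first term by \eqref{cheap}, and the second by Lemma~\ref{jensen} with $\varrho=Q(y,\cdot)$.
\end{proof}

\begin{cor}\label{stress}
For every $r\in I$ one has $\mu_r=\EE(r,z(r),d(r);\cdot)$. If $r\in I\cap G$, then $\PP(r,z(r))=F'(r)$.
\end{cor}
\begin{proof}
Take $s=r$ and $v=\pi_R(z(r))$ in \eqref{weakstab}. By \eqref{trunc} we get $\mu_r(\overline U)\le\EE(r,z(r),d(r))$. So \eqref{lower} is an equality.

Let $r\in I\cap G$ and $c\in\R$. Put $\xi_m:=\nabla\hat z_m(r)+\nabla w(r)$ and $\xi:=\nabla z(r)+\nabla w(r)$. The functions
\[
q_m:=f(\xi_m+c\nabla\dot w(r))-f(\xi_m)
\]
are bounded in $L^2$. Let $q$ be a weak cluster point. Lemma~\ref{lem:lsc}, with $w(r)+c\dot w(r)$ in place of $w(r)$, gives
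\[
\mu_r+q\LL\ge f(\xi+c\nabla\dot w(r))\LL .
\]
The absolutely continuous part of $\mu_r$ is $f(\xi)\LL$. Hence $q\ge f(\xi+c\nabla\dot w(r))-f(\xi)$ a.e.

Since $Df$ is bounded and $\nabla\hat z_m(r)=\nabla z_m(r)$ outside a set of vanishing measure, $\PP(r,\hat z_m(r))\to F'(r)$. Integrating the inequality for $q$ and using Taylor's formula, we obtain
\[
cF'(r)\ge c\,\PP(r,z(r))-Cc^2 .
\]
We conclude by letting $c\to0$ from both sides.
\end{proof}

\subsection{Equality of the two damage fields}\label{sub:equal}

\begin{prop}\label{equal}
For every $r\in I$ and every rectifiable $\Gamma\subseteq U\cap\overline\Omega$, one has $b(r)=d(r)$ on $\Gamma$.
\end{prop}
\begin{proof}
We may assume that $r>0$ and that $\Gamma$ contains $J_{z(s)}$ for all $s\in I$. Let $0=t_0<\dots<t_J=r$ be one of the fixed partitions. We denote by an index $i$ the values of $z,d,b,\ell$ at $t_i$.

\emph{Step 1: a global estimate.} By \eqref{trunc}, there is $R$ such that $v_i:=\pi_R(z_i)$ satisfies
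\[
\EE(t_{i-1},v_i,d_i)\le\EE(t_{i-1},z_i,d_i)+J^{-2},\qquad i=1,\dots,J .
\]
Let $y_i:=[v_i]$. We apply Proposition~\ref{weak} to the times $t_{i-1}\le t_i$ and to $v_i$. The difference $h_1-h_2$ is
\[
e_i:=\ell_i-\ell_{i-1}+Q(y_i,b_{i-1})-y_i(d_i-d_{i-1}),
\]
and $h_1\wedge h_2=h_1-e_i^+$. These expressions make sense on all of $\Gamma$, and $h_1-e_i^+$ vanishes where $y_i=0$. Hence \eqref{weakstab} gives
\begin{align*}
\mu_{t_{i-1}}(\overline U)+\int_\Gamma e_i^+\d\HH&\le\EE(t_{i-1},v_i,d_i)+\int_\Gamma(\ell_i-\ell_{i-1})\d\HH\\
&\le\EE(t_{i-1},z_i,d_i)+\lambda_{t_i}(\overline U)-\lambda_{t_{i-1}}(\overline U)+J^{-2}.
\end{align*}
By \eqref{masses} and Corollary~\ref{stress}, this reads
\[
\int_\Gamma e_i^+\d\HH\le F(t_i)-F(t_{i-1})-\big(\FF(t_i,z_i,d_i)-\FF(t_{i-1},z_i,d_i)\big)+J^{-2}.
\]
We sum over $i$. By Corollary~\ref{stress} and Lemma~\ref{riemann}, along the sequence of partitions
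\begin{equation}\label{small}
\int_\Gamma\sum_{i=1}^Je_i^+\d\HH\longrightarrow0 .
\end{equation}

\emph{Step 2: a pointwise estimate.} Fix $\eps\in(0,1)$ and put $b_i^\eps:=b_i\vee\eps$. By the definition of $b$ we have $\ell_i-\ell_{i-1}\ge g(b_i)-g(b_{i-1})$. Using $b_i$ as a competitor in the minimum in \eqref{Q}, we find
\[
\ell_i-\ell_{i-1}+Q(y_i,b_{i-1})\ge y_i(b_i-b_{i-1})\ge y_i(b_i^\eps-b_{i-1}^\eps).
\]
Moreover $Q\ge0$, and by convexity the slope of $g$ in $[\eps,1]$ is at least $g(\eps)$. So we also have
\[
\ell_i-\ell_{i-1}+Q(y_i,b_{i-1})\ge g(\eps)(b_i^\eps-b_{i-1}^\eps).
\]
As $d_i\ge d_{i-1}$, these two inequalities imply
\[
e_i\ge\big(y_i\vee g(\eps)\big)\big((b_i^\eps-d_i)-(b_{i-1}^\eps-d_{i-1})\big).
\]
Consequently
\[
(b_i^\eps-d_i)-(b_{i-1}^\eps-d_{i-1})\le\frac{e_i^+}{g(\eps)} .
\]
The left-hand side telescopes. Since $b(0)=d(0)$, we arrive at
\[
b(r)-d(r)\le\eps+\frac1{g(\eps)}\sum_{i=1}^Je_i^+\qquad\text{on }\Gamma .
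\]
By \eqref{small}, the sum vanishes $\HH$-a.e.\ along a subsequence of partitions. Letting $\eps\to0$ we get $b(r)\le d(r)$. The opposite inequality is in Lemma~\ref{jensen}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{compact}]
Let $r\in I$, $v\in\VV\cap BV$, and $a\in\ZZ$ with $a\ge d(r)$. By Proposition~\ref{equal}, $b(r)=d(r)$ on $J_v$. So in Proposition~\ref{weak} with $s=r$ we have
\[
h_2=\min_{[d(r),1]}p_{[v]}-g(d(r))\le(1-a)[v]+g(a)-g(d(r)).
\]
By Corollary~\ref{stress}, it follows that
\begin{equation}\label{GSr}
\FF(r,z(r),d(r))\le\FF(r,v,a).
\end{equation}
This extends to all $v\in\VV$ by \eqref{trunc}.

Along the partitions of $[0,t]$, we test \eqref{GSr} at $t_{i-1}$ with $(z(t_i),d(t_i))$ and sum over $i$. Lemma~\ref{riemann} gives
\[
\FF(t,z(t),d(t))\ge F(0)+\int_0^tF'\d s=\mu_t(\overline U)+\lambda_t(\overline U).
\]
Thus $\DD(d(t))\ge\lambda_t(\overline U)$. Since $\lambda_t\ge g(d(t))\HH$, we conclude that
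\begin{equation}\label{final}
\lambda_t=g(d(t))\HH,\qquad\FF(t,z(t),d(t))=F(t).
\end{equation}

So far $t$ was fixed. We now carry out the construction for every $t\in[0,T]$, and each time we keep only the pair $(z(t),d(t))$. The measures $\lambda_t$, the function $F$ and the set $G$ were chosen once for all in Proposition~\ref{prop:power}.

The first identity in \eqref{final} and the monotonicity of $\lambda_t$ give (IR). Condition (GS) is \eqref{GSr} with $r=t$. By Corollary~\ref{stress}, $\PP(t,z(t))=F'(t)$ for all $t\in G$. So the power is integrable, and the second identity in \eqref{final} is (EB). The initial condition holds by construction. Finally, the stated convergence of energies and measures follows from \eqref{final} and Proposition~\ref{prop:power}.
\end{proof}

\subsection{Characterization of the irreversible variable}\label{sub:history}

It remains to prove \eqref{history}. Assume that $\psi$ is of class $C^1$ with $\psi'<1$ in $(0,+\infty)$, and let $(z,d)$ be any energetic solution. For finite $y$, the convex function $p_y$ has the unique minimizer $a_y=1-\psi'(y)$. It is therefore strictly decreasing in $[0,a_y]$ and strictly increasing in $[a_y,1]$.

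Test (GS) at time $s$ with $v=z(s)$ and $a=d(s)\vee a_{[z(s)]}$. This field belongs to $\ZZ$, because $g(a_y)\le\psi(y)$ and $\int\psi([z(s)])\d\HH$ is finite by \eqref{py}. We obtain
\[
d(s)\ge a_{[z(s)]} .
\]
Where the opening is infinite, this already follows from the finiteness of the energy.

In particular, every set $J_{z(s)}$ is contained, up to a null set, in $\{d(T)>0\}$, on which $\HH$ is $\sigma$-finite. So $\delta_h(t)$ is well defined, and it is a supremum over countably many times. Since $y\mapsto a_y$ is continuous and nondecreasing,
\[
d(t)\ge d^*:=d^0\vee a_{\delta_h(t)} .
\]

For the converse inequality, let $t>0$ and take the partitions of $[0,t]$ given by Lemma~\ref{riemann} for $\theta(s)=\PP(s,z(s))$. Write $z_i,d_i$ for the values at the nodes, and put $\tilde d_i:=d_{i-1}\vee(d_i\wedge d^*)$. We test (GS) at $t_{i-1}$ with $(z_i,\tilde d_i)$ and sum over $i$. By (EB) and Lemma~\ref{riemann},
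\[
\limsup\sum_{i=1}^J\big(\FF(t_{i-1},z_i,d_i)-\FF(t_{i-1},z_i,\tilde d_i)\big)\le0 .
\]
The fields $d_i$ and $\tilde d_i$ differ only in $A:=\{d(t)>d^*\}$. On this set $[z_i]\le\delta_h(t)<+\infty$. The $i$-th summand equals
\[
\int_A\int_{d_{i-1}\vee d^*}^{d_i\vee d^*}\big(g'(a)-[z_i]\big)\d a\d\HH .
\]
Hence the sum is at least
\[
\int_A\big(p_{\delta_h(t)}(d(t))-p_{\delta_h(t)}(d^*)\big)\d\HH,
\]
which does not depend on the partition. The integrand is positive, since $d(t)>d^*\ge a_{\delta_h(t)}$ on $A$. Therefore $\HH(A)=0$. For $t=0$ we have $d(0)=d^0\le d^*$. This proves \eqref{history} and completes the proof of Theorem~\ref{main}.\qed

\section{Parabolic unloading}\label{sec:parabola}

A sequence of energetic solutions with the same data is a sequence of approximate evolutions. So Theorem~\ref{compact} also states a closure property of the set of solutions. We show that this property is lost if the tangent line in \eqref{Phi} is replaced by the parabola of \cite{Riva},
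\[
\widetilde\Phi(y,\gamma):=\begin{cases}\psi(\gamma)-\dfrac{\psi'(\gamma)}{2\gamma}(\gamma^2-y^2),&\text{if }y<\gamma,\\[4pt] \psi(y),&\text{otherwise.}\end{cases}
\]
In this section, an energetic solution is a map $t\mapsto z(t)$ which minimizes
\[
v\mapsto\BB(t,v)+\int\widetilde\Phi([v],\delta_h(t))\d\HH
\]
at each time and satisfies the corresponding energy balance.

We take $N=1$ and $f(\xi)=\min_P\{\frac12|\xi-P|^2+|P|\}$. In addition to \eqref{psi}, let $\psi$ be of class $C^2$ with $-K\le\psi''<0$, as for the exponential law. Fix $l,T>0$ such that
\begin{equation}\label{short}
K\big(l+2T/\psi'(T)\big)\le1 .
\end{equation}
Let $\Omega=(0,l)\times(0,1)^{n-1}$ and $U=(-1,l+1)\times(0,1)^{n-1}$. The datum $w(t)$ is continuous, equals $0$ for $x_1\le0$, equals $X(t):=l\psi'(t)+2t$ for $x_1\ge l$, and is affine in between.

\begin{prop}
For $0<\eps<l/2$, the deformations given in $\Omega$ by
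\[
u_\eps(t,x):=\psi'(t)x_1+t\chi_{\{x_1>l/2-\eps\}}+t\chi_{\{x_1>l/2+\eps\}}
\]
define energetic solutions for $\widetilde\Phi$ in $[0,T]$, all with the same data. Their limit as $\eps\to0$ is not stable at any positive time.
\end{prop}
\begin{proof}
Put $\sigma:=\psi'(t)$. On both cracks $\delta_h(t)=t$. The energy is $\frac l2\sigma^2+2\psi(t)$, and its derivative is $\sigma\dot X(t)$. This is the energy balance.

By slicing along the lines parallel to the first axis, it suffices to check stability in one dimension. Let a competitor have openings $y_1,y_2$ at the two cracks. Let $y_0$ be the sum of its other openings, of its Cantor variation and of $\int|P|$, where $P$ is optimal in the definition of $f$. Since $\psi$ is subadditive and $\psi(y)\le y$, its energy is at least
\[
\frac{\big((X(t)-y_0-y_1-y_2)^+\big)^2}{2l}+\psi(y_0)+\widetilde\Phi(y_1,t)+\widetilde\Phi(y_2,t).
\]
By monotonicity, we may assume that $y_0+y_1+y_2\le X(t)$. Set
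\[
A:=y_0+\sum_{j=1}^2(y_j-t)^+,\qquad B:=\sum_{j=1}^2(t-y_j)^+ .
\]
For $t>0$ we have $\psi(y_0)\ge\sigma y_0-\frac K2y_0^2$ and
\[
\widetilde\Phi(y,t)\ge\psi(t)+\sigma(y-t)+\frac\sigma{2t}\big((t-y)^+\big)^2-\frac K2\big((y-t)^+\big)^2 .
\]
So the energy of the competitor exceeds that of $u_\eps(t)$ by at least
\[
\frac{(A-B)^2}{2l}+\frac{\sigma B^2}{4t}-\frac K2A^2\ge\frac12\Big(\frac1{l+2t/\sigma}-K\Big)A^2\ge0,
\]
where we used \eqref{short}. For $t=0$ the same computation applies, with $B=0$ and without the second term.

The limit has a single crack, with opening and maximal opening $2t$, while the stress is $\psi'(t)$. Transferring a small elongation $c>0$ from the bulk to the crack changes the energy by
\[
\big(\psi'(2t)-\psi'(t)\big)c+o(c),
\]
which is negative for $t>0$.
\end{proof}

With the law \eqref{Phi} the two cracks could not coexist. Closing one of them and doubling the other would change the energy by $\psi(2t)-\psi(t)-t\psi'(t)<0$. The proposition does not rule out existence for $\widetilde\Phi$. It shows that a proof would have to use more about the approximations than stability and energy balance.

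\end{document}
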